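\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{MainThm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\one}{\mathsf{S}}
\newcommand{\MZ}{\mathsf{M}\ZZ}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\KGL}{\mathsf{KGL}}
\newcommand{\kgl}{\mathsf{kgl}}
\newcommand{\KQ}{\mathsf{KQ}}
\newcommand{\kq}{\mathsf{kq}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\PPP}{\mathsf{P}}
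\newcommand{\can}{\operatorname{can}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Stable motivic $\pi_1$ of local rings and rings of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the groups $\pi_{1+n\alpha}\one$ of the motivic sphere spectrum over $\ZZ$ in every weight $n$; for instance $\pi_1\one\cong(\ZZ/2)^4$. Over every Dedekind domain we describe the corresponding Nisnevich sheaves in terms of Milnor and Hermitian $K$-theory. In weight zero we establish Morel's $\pi_1$-sequence over the ring of integers of every number field. No prime is inverted and no completion is taken. The proofs rest on a description of the lowest cells of the cofiber of the unit map for very effective Hermitian $K$-theory over $\ZZ$.
\end{abstract}
\maketitle

\section{Introduction}

Morel's $\pi_1$-conjecture predicts that the motivic sphere spectrum $\one$ over a field $k$ fits into a short exact sequence
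\begin{equation}\label{eq:morel}
0\to K^M_2(k)/24\to\pi_1\one\to k^\times/2\oplus\ZZ/2\to0 .
\end{equation}
Ormsby and {\O}stv{\ae}r \cite{OO} proved this, after inverting the exponential characteristic $p$, for fields of cohomological dimension at most $2$ with $p\ne2,3$. R\"ondigs, Spitzweck and {\O}stv{\ae}r \cite{RSO} treated all fields with $p\neq2$ and all weights, again after inverting $p$. Bachmann and Hopkins \cite{BH26} have now computed the $p$-completed stems in characteristic $p$, so the problem over fields is essentially settled.

The sphere spectrum, however, is defined over $\ZZ$, and far less is known over bases of mixed characteristic. The $0$-line over $\ZZ$ was determined only recently, by R\"ondigs \cite{Ron26}. In this paper we determine the $1$-line over $\ZZ$, and the $1$-line of homotopy sheaves over any Dedekind domain.

Write $S^{m+n\alpha}=(S^1)^{\wedge m}\wedge\GG_m^{\wedge n}$. For $\E\in\SH(\ZZ)$ and a ring $R$, let $\pi_{m+n\alpha}\E(R)$ be the homotopy group of the pullback of $\E$ to $R$. Let $\kq\in\SH(\ZZ)$ be the very effective cover of the Hermitian $K$-theory spectrum $\KQ$, and put $GW_1(R)=\pi_1\KQ(R)$. We write $K^M_m(R)$ for the motivic cohomology group $H^m(R,\ZZ(m))$, which is Milnor $K$-theory when $R$ is a field.

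\begin{MainThm}\leavevmode
\begin{enumerate}
\item Let $R$ be $\ZZ$, a regular local ring containing a field, or a henselian local ring which is ind-smooth over a Dedekind domain. Put $d=12$ if $2=0$ in $R$, and $d=24$ otherwise. For every $n\in\ZZ$ there is a natural short exact sequence
\[
0\to K^M_{2-n}(R)/d\xrightarrow{\nu_*}\pi_{1+n\alpha}\one(R)\to\pi_{1+n\alpha}\kq(R)\to0 .
\]
On symbols, $\nu_*$ is multiplication by the Hopf map $\nu$. Moreover, $\pi_{m+n\alpha}\one(R)\cong\pi_{m+n\alpha}\kq(R)$ for $m\le0$.
\item For any ring $A$ of $S$-integers in a number field there is a short exact sequence
\[
0\to K_2(A)/24\xrightarrow{\nu_*}\pi_1\one(A)\to GW_1(A)\to0 .
\]
\item The $1$-line over $\ZZ$ is
\[
\pi_{1+n\alpha}\one(\ZZ)\cong
\begin{cases}
\ZZ/2&n\ge3\\
\ZZ/24\oplus\ZZ/2&n=2\\
(\ZZ/2)^3&n=1\\
(\ZZ/2)^4&n=0\\
(\ZZ/2)^3&n=-1\\
\ZZ/48\oplus\ZZ/2&n=-2\\
\ZZ/2&n\le-3.
\end{cases}
\]
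\end{enumerate}
\end{MainThm}

Passing to stalks, (1) gives an exact sequence of Nisnevich sheaves on smooth schemes over any Dedekind domain. By Popescu's theorem, (1) also covers every henselian unramified regular local ring.

\begin{ex}
The following consequences are proved in Corollaries \ref{cor:zero} and \ref{cor:relation} and Theorem \ref{thm:Z}.
\begin{itemize}
\item If $R$ is a local ring as in (1) and $2\in R^\times$, then \eqref{eq:morel} holds with $R$ in place of $k$.
\item If $k$ is a field of characteristic $2$, then $\pi_1\one(k)\cong K^M_2(k)/12$.
\item The relation $12\nu=\eta^2\eta_s$ holds over $\ZZ$, hence over every scheme.
\item For $n\ge3$, the nonzero element of $\pi_{1+n\alpha}\one(\ZZ)$ is detected by the de Rham invariant in $L_1^s(\ZZ)$. It vanishes over every field, so the answer over $\ZZ$ does not consist of the unramified classes over $\QQ$.
\end{itemize}
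\end{ex}

One would like to have (1) for every regular local ring, and we do not prove this. Our argument needs the conditions of Definition \ref{def:adm}. We have not verified them for ramified rings of dimension at least $2$ in general, where Gersten injectivity is known to fail for $K$-theory \cite{Feld}. Nor do we treat general non-henselian local rings of mixed characteristic, or nonzero weights over general number rings.

\subsection{Relation to other work}
The form of the sequence in (1), and the idea of comparing $\one$ with Hermitian $K$-theory separately modulo $\eta$ and with $\eta$ inverted, come from \cite{RSO}. We use the main theorem of that paper as input. For fields, (1) can also be extracted from \cite{RSO} and \cite{BH26}; what is new here is mixed characteristic. The Hopkins--Morel isomorphism over $\ZZ$, proved in \cite{BH26}, is essential for us.

R\"ondigs \cite{Ron26} computes the $0$-line over $\ZZ$ and over $\ZZ_{(p)}$, $p>5$, by comparison with $\kq$. He notes that his results do not reach homotopy sheaves or general number rings. The last sentence of (1) extends this comparison to sheaves. Bachmann and {\O}stv{\ae}r \cite{BO} give topological models for the $2$-complete stems of $2$-regular number rings in which $2$ is inverted, such as $\ZZ[1/2]$. The relation $12\nu=\eta^2\eta_s$ was suggested in \cite{DI} and proved over fields in \cite{OO,RSO}.

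\subsection{Outline of the argument}
In topology, $ko/S$ begins with a $4$-cell and a $6$-cell joined by $\eta$. We lift this picture to $\SH(\ZZ)$. In \S\ref{sec:conn} we prove a Hurewicz theorem and a Nakayama lemma for $\eta$. In \S\ref{sec:cells} we construct a map $\Sigma^{2+2\alpha}\one/\eta\to\kq/\one$ and show that its cofiber is highly connective. The margin is large enough to absorb the loss of one degree of connectivity over a one-dimensional base. This yields (1) in \S\ref{sec:pi1} and (2) in \S\ref{sec:number}. We deduce (3) in \S\ref{sec:Z}.

\subsection{Notation and computational input}
We write $\eta\in\pi_\alpha\one$ and $\nu\in\pi_{1+2\alpha}\one$ for the motivic Hopf maps, $\eta_s\in\pi_1\one$ for the simplicial one, and $\rho=[-1]$. The spectrum $\MZ$ is Spitzweck's \cite{Spi18}, so $\pi_{m+n\alpha}\MZ(R)=H^{-m-n}(R,\ZZ(-n))$. All our homotopy groups commute with filtered colimits of rings.

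A spectrum is \emph{built from} a family if it lies in the closure of that family under colimits and extensions. The category $\SH(S)_{\ge c}$ consists of the spectra built from the $\Sigma^{m+n\alpha}X_+$ with $X$ smooth over $S$ and $m\ge c$. We call $\E$ \emph{$c$-connective over $R$} if $\pi_{m+n\alpha}\E(R)=0$ for all $m<c$ and all $n$. We add ``in weights $\le w$'' if this is required only for $n\le w$.

We use the following results.
\begin{enumerate}
\item[(I1)] Over a Dedekind domain $D$, both vanishing and membership in $\SH(D)_{\ge c}$ can be tested on residue fields \cite[Proposition B.3]{BHoy}. Objects of $\SH(D)_{\ge0}$ are $(-1)$-connective over $D$ and over the henselian local rings of smooth $D$-schemes \cite{Dru}. Over a perfect field $k$, a spectrum lies in $\SH(k)_{\ge c}$ if and only if it is $c$-connective over all finitely generated field extensions. It is then $c$-connective over all essentially smooth local $k$-algebras \cite{Mor05,Mor12}.

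\item[(I2)] Motivic cohomology vanishes in negative weights. Let $R$ be local and essentially smooth over a field or a Dedekind domain, with fraction field $K$. Then $H^i(R,\ZZ(j))=0$ for $i>j$, and $K^M_j(R)/N\to K^M_j(K)/N$ is injective for every $N$ \cite{Gei}. For a field $k$ of characteristic $p>0$ we have $H^i(k,\ZZ/p^r(j))=0$ unless $i=j$ \cite{GL}. Finally, $H^i(\ZZ,\ZZ(j))=0$ for $i>j$, and $K^M_j(\ZZ)=\ZZ/2\{\rho^j\}$ for $j\ge1$ \cite[\S10]{KRO}.

\item[(I3)] Over $\ZZ$ we have $\MGL/(x_1,x_2,\dots)\simeq\MZ$ \cite{BH26}. Consequently, for suitable generators $x_i$ of the Lazard ring, the effective cover $\kgl$ of $\KGL$ is $\MGL/(x_2,x_3,\dots)$ \cite{Spi10}. It is very effective and stable under base change. There is a cofiber sequence $\Sigma^{1+\alpha}\kgl\xrightarrow{\beta}\kgl\to\MZ$, where $\beta$ is the Bott class; see also \cite{BEM}.

\item[(I4)] The spectrum $\KQ$ is stable under base change and represents homotopy symmetric Grothendieck--Witt theory on regular schemes \cite{CHN}. Over a field or a Dedekind domain, the forgetful map identifies the cofiber of $\eta$ on the very effective cover of $\KQ$ with $\kgl$ \cite[Theorem 4.3]{KRO}. This is the \emph{Wood sequence}. Very effective covers commute with essentially smooth base change \cite[Appendix B]{BHoy}. The complex realization of $\kq$ is $ko$ \cite{ARO}.

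\item[(I5)] We have $\eta\nu=0$ over $\ZZ$ \cite{DI}.

\item[(I6)] Over a field of characteristic $0$, the unit $\one[\eta^{-1}]\to\kq[\eta^{-1}]$ is an isomorphism on the $0$-line. The source has trivial $1$- and $2$-lines \cite{Ron16}, and the target has trivial $1$-, $2$- and $3$-lines.

\item[(I7)] Over a field $k$ of exponential characteristic $p\ne2$, multiplication by $\nu$ embeds $(K^M_{2-n}(k)/24)[1/p]$ into $\pi_{1+n\alpha}\one(k)[1/p]$ \cite{RSO}.
\end{enumerate}

\section{Connectivity modulo $\eta$}\label{sec:conn}

Let $\can$ denote either of the maps $\one/\eta\to\MZ$ and $\kgl\to\MZ$ extending the unit. The cofibers of $\one\to\one/\eta$ and $\one\to\kgl$ are built from spheres of positive weight. Hence $[\one/\eta,\MZ]$ and $[\kgl,\MZ]$ are infinite cyclic, generated by $\can$.

\begin{lemma}\label{lem:Hbar}
The cofiber $\overline{\mathsf H}$ of $\can\colon\one/\eta\to\MZ$ is built from the spheres $S^{m+n\alpha}$ with $m\ge2$ and $n\ge1$.
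\end{lemma}
\begin{proof}
Factor $\can$ through $\MGL$. Schubert cells and homotopy purity give $\MGL$ a cell structure with cells $S^{q(1+\alpha)}$. The cells with $q\le1$ form the Thom spectrum over $\PP^1$, which is $\Sigma^{-1-\alpha}\PP^2=\one/\eta$. By (I3), the cofiber of $\MGL\to\MZ$ is built from the spectra $\Sigma^{r+q(1+\alpha)}\MGL$ with $r,q\ge1$.
\end{proof}

\begin{prop}\label{prop:hurewicz}
Let $w\in\ZZ\cup\{\infty\}$. Suppose that $\E/\eta$ is $c'$-connective over $R$ for some $c'$, and that $\MZ\wedge\E$ is $c$-connective over $R$ in weights $\le w$. Then $\E/\eta$ is $c$-connective over $R$ in weights $\le w$, and
\[
\can\colon\pi_{c+n\alpha}(\E/\eta)(R)\to\pi_{c+n\alpha}(\MZ\wedge\E)(R)
\]
is bijective for $n\le w$.
\end{prop}
\begin{proof}
All connectivity statements are over $R$ and in weights $\le w$. Suppose $\E/\eta$ is $s$-connective, and put $\mathsf Y=\overline{\mathsf H}\wedge\E$. By Lemma \ref{lem:Hbar}, $\mathsf Y/\eta=\overline{\mathsf H}\wedge\E/\eta$ is $(s+2)$-connective. So for $m<s+2$ and $n\le w$, every element of $\pi_{m+n\alpha}\mathsf Y(R)$ is divisible by all powers of $\eta$.

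Now $\eta$ annihilates the homotopy groups of $\MZ\wedge\E$, and $\eta^2$ annihilates those of $\E/\eta$. Thus $\eta^3$ annihilates those of $\mathsf Y$, and $\mathsf Y$ is $(s+2)$-connective. It follows that $\can$ is bijective in degrees $m\le s$. The proposition follows by induction on $s$, starting from $s=\min(c,c')$.
\end{proof}

The next result adapts arguments of Levine \cite{Lev} and Bachmann \cite{Bac18}. We give a proof because we need it at the prime $2$ in characteristic $2$.

\begin{prop}\label{prop:nakayama}
Let $k$ be a finite field, or a field of characteristic $0$ with $\cd_2k<\infty$. If $\E\in\SH(k)$ is very effective and $\E/\eta\in\SH(k)_{\ge c}$, then $\E\in\SH(k)_{\ge c}$. In particular, $\E/\eta=0$ implies $\E=0$.
\end{prop}
\begin{proof}
Over a perfect field, an effective spectrum is very effective if and only if it lies in $\SH(k)_{\ge0}$, if and only if its weight zero homotopy sheaves vanish in negative degrees \cite[Proposition 4]{Bac17}. By induction and desuspension, it therefore suffices to take $c=1$ and to show that $\pi_0\E(L)=0$ for each finitely generated extension $L/k$.

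Choose $N$ such that $I^N(L')=0$ for every finite extension $L'/L$, where $I\subset GW$ is the fundamental ideal. In characteristic $\ne2$ this is possible by the Milnor conjecture, since $\cd_2L<\infty$. In characteristic $2$ it is possible because $[L':L'^2]=[L:L^2]$ is finite \cite[III \S5]{MH}. Since $c=1$, the map $\eta^N\colon\pi_{-N\alpha}\E(L)\to\pi_0\E(L)$ is surjective. We show that it is zero.

Choose a map from a sum of spectra $\Sigma^\infty X_+$, with $X$ smooth, to $\E$ which is surjective on the weight zero sheaf $\underline\pi_0$. Its cofiber lies in $\SH(k)_{\ge1}$ by the first paragraph, so it is surjective on $\pi_{-N\alpha}(-)(L)$. We may thus assume $\E=\Sigma^\infty X_+$. Then $\pi_{-N\alpha}\E(L)$ is a quotient of $\pi_0\Sigma^\infty(X\times\GG_m^N)_+(L)$.

By \cite[\S3.5]{EHKSY1}, this last group is generated by framed correspondences
\[
\Spec L\leftarrow Z\xrightarrow{(f,u_1,\dots,u_N)}X\times\GG_m^N
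\]
with $Z$ finite over $L$. By \cite{EHKSY2}, such a generator maps to the Gysin transfer from $Z$ of $f\cdot[u_1]\cdots[u_N]$. Gysin transfers are natural in the spectrum, so they commute with $\eta^N$. Finally $\SH(Z)=\SH(Z_{\rm red})$, and at each point $\Spec L'$ of $Z_{\rm red}$ the class $\eta^N[u_1]\cdots[u_N]$ lies in $I^N(L')=0$.
\end{proof}

\begin{cor}\label{cor:basechange}
Let $D$ be $\FF_p$ or a ring of $S$-integers in a number field, and let $R$ be ind-smooth over $D$. Then $\pi_{m+n\alpha}\kq(R)\cong\pi_{m+n\alpha}\KQ(R)$ for $m,n\ge0$.
\end{cor}
\begin{proof}
It suffices to show that the pullback of $\kq$ to $D$ is the very effective cover of $\KQ$ over $D$. The cofiber $\mathsf J$ of the comparison map is very effective, and $\mathsf J/\eta=0$ by (I3) and (I4). So $\mathsf J$ vanishes at all finite residue fields by Proposition \ref{prop:nakayama}. It vanishes at a generic point of characteristic $0$ by essentially smooth base change. Hence $\mathsf J=0$ by (I1).
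\end{proof}

\section{The cofiber of the unit map}\label{sec:cells}

In this section the base is $\ZZ$. Put
\[
\C=\kq/\one,\qquad\PPP=\Sigma^{2+2\alpha}\one/\eta .
\]
The complex realization of $\C$ is $ko/S$. It is $3$-connected, with $\pi_4(ko/S)=H_4(ko;\ZZ)\cong\ZZ$ and $\pi_5(ko/S)=\pi_6(ko/S)=0$. The sequence $0\to\pi_4ko\to\pi_4(ko/S)\to\pi_3S\to0$ shows that $\pi_4ko$ has index $24$. For $g\colon\PPP\to\C$, let $\deg g\in\pi_4(ko/S)\cong\ZZ$ be the realization of the restriction of $g$ to the bottom cell.

By (I5) we can fix an extension $t\colon\Sigma^{-1}\PPP\to\one$ of $\nu$.

\begin{lemma}\label{lem:maps}\leavevmode
\begin{enumerate}
\item The map $\Sigma t$ lifts to $\varphi_0\colon\PPP\to\C$, and $\deg\varphi_0$ is prime to $24$.
\item There is a map $\psi\colon\PPP\to\kq$ whose composite with $\kq\to\C$ has degree $24$. Its restriction to the bottom cell maps to $\pm2\beta^2$ in $\kgl$.
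\item There is a map $\varphi\colon\PPP\to\C$ of degree $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dual of $\one/\eta$ is $\Sigma^{-1-\alpha}\one/\eta$. So (I4) gives
\[
[\Sigma^i\PPP,\kq]=\pi_{i+3+3\alpha}\kgl(\ZZ)=K_i(\ZZ).
\]
The obstruction to lifting $\Sigma t$ lies in $K_{-1}(\ZZ)=0$. The degree of a lift maps to the realization of $\nu$, which generates $\pi_3S$. This proves (1).

Let $\psi$ correspond to $\beta^3$. Restriction to the bottom cell is the boundary map of the Wood sequence. In topology the boundary $\pi_6ku\to\pi_4ko$ is onto, because $\pi_5ko=0$. So $\psi$ realizes on the bottom cell to a generator of $\pi_4ko$, and the complexification of this generator is $\pm2\beta^2$. After changing the sign of $\psi$ if necessary, we get (2). An integral combination of the maps in (1) and (2) gives (3).
\end{proof}

Let $\Q$ be the cofiber of $\varphi$. It is very effective. Its realization is $6$-connected, since the realization of $\varphi$ is bijective on $\pi_4$, both sides have $\pi_5=0$, and $\pi_6(ko/S)=0$.

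\begin{prop}\label{prop:homology}
The module $\MZ\wedge\Q$ is built from the modules $\Sigma^{m+n\alpha}\MZ$ with $m\ge4$ and $n\ge3$.
\end{prop}
\begin{proof}
Since $\MZ\wedge\Q$ is a retract of $\mathsf N=\MZ\wedge\Q/\eta$, it suffices to treat $\mathsf N$. Write $T^q=\Sigma^{q(1+\alpha)}\MZ$. By (I2), for $i\ge0$,
\begin{equation}\label{eq:orth}
[T^q,\Sigma^iT^{q'}]_{\MZ}=H^{2(q'-q)+i}(\ZZ,\ZZ(q'-q))=0\quad\text{unless $q=q'$ and $i=0$}.
\end{equation}
The mapping spectrum from $T^q$ to $T^{q'}$ is zero for $q'<q$ and is $\ZZ$ for $q'=q$.

Let $\mathsf M$ be a module built from the $T^q$ with $q\ge0$, and form its effective covers and slices in $\MZ$-modules. These functors are exact and preserve colimits. Hence $f_q\mathsf M$ is built from the $T^{q'}$ with $q'\ge q$, and $s_q\mathsf M=T^q\otimes K_q(\mathsf M)$ for a connective complex of abelian groups $K_q(\mathsf M)$. By \eqref{eq:orth} we have $H_0K_q(\mathsf M)=\pi_{q(1+\alpha)}\mathsf M(\ZZ)$.

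Let $\mathsf X$ be the fiber of $\kq\to\Q$, an extension of $\PPP$ by $\one$. Then $\mathsf N$ is the cofiber of
\[
\mathsf N_1=\MZ\wedge\mathsf X/\eta\longrightarrow\mathsf N_2=\MZ\wedge\kgl .
\]
By \eqref{eq:orth}, $\mathsf N_1$ is a finite sum of modules $T^q$. So $K_q(\mathsf N_1)$ is concentrated in degree $0$, and complex realization identifies it with $H_{2q}$ of the realization of $\mathsf X/\eta$.

By (I3), $K_*(\mathsf N_2)$ is the Koszul complex of $H_*MU$ on the Hurewicz images of $x_2,x_3,\dots$. For $q\le3$ this complex has length at most one. Its differential is injective there, because the $x_i$ are algebraically independent in $H_*MU$. The same complex computes $H_*ku$ in this range. So for $q\le3$, the complex $K_q(\mathsf N_2)$ is concentrated in degree $0$, and realization identifies it with $H_{2q}ku$.

The realization of $\Q/\eta$ is $6$-connected. Hence $K_q(\mathsf N_1)\to K_q(\mathsf N_2)$ is bijective for $q\le2$ and surjective for $q=3$. Thus $s_q\mathsf N=0$ for $q\le2$, the slice $s_3\mathsf N$ is built from $\Sigma T^3$, and $f_4\mathsf N$ is built from the $T^q$ with $q\ge4$.
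\end{proof}

By Proposition \ref{prop:homology}, there are no nonzero maps from $\Q$ to any $\Sigma^{i+2\alpha}\MZ$. So there is a unique map
\[
\kappa\colon\C\to\Sigma^{2+2\alpha}\MZ\quad\text{with}\quad\kappa\varphi=\can .
\]
Let $\theta$ be the composite of $\kappa$ with $\kq\to\C$.

\begin{lemma}\label{lem:theta}
We have $\kappa g=(\deg g)\can$ for every $g\colon\PPP\to\C$. The map $\theta$ factors through a map $\theta'\colon\kgl\to\Sigma^{2+2\alpha}\MZ$, and $\theta'\circ\beta^2=\pm12\can$.
\end{lemma}
\begin{proof}
The map $\kappa g$ is an integer multiple of $\can$, and realization shows that the integer is $\deg g$. As the target of $\theta$ is an $\MZ$-module, $\theta$ extends over $\kq\wedge\MZ$, hence over $\kq/\eta=\kgl$. The composite $\theta'\circ\beta^2$ is again a multiple of $\can$. Lemma \ref{lem:maps}(2) gives $\theta'(\pm2\beta^2)=24$, which determines the multiple.
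\end{proof}

\begin{defn}\label{def:adm}
A domain $R$ with fraction field $K$ is \emph{admissible} if:
\begin{enumerate}
\item[(A)] every $\E\in\SH(\ZZ)_{\ge0}$ is $(-1)$-connective over $R$, and is $0$-connective over $R$ if $2=0$ in $R$;
\item[(B)] $\MZ$ is $0$-connective over $R$;
\item[(C)] $K^M_m(R)/d\to K^M_m(K)/d$ is injective for all $m$, with $d$ as in the Main Theorem.
\end{enumerate}
\end{defn}

By (I1) and (I2), the following rings are admissible: fields; essentially smooth local rings over a prime field; henselian local rings of smooth schemes over a Dedekind domain of characteristic $0$; and $\ZZ$. For $\ZZ$, condition (C) holds because $\rho^m$ is nonzero in $K^M_m(\mathbb R)/2$.

\begin{prop}\label{prop:Q}\leavevmode
\begin{enumerate}
\item The spectrum $\Q$ is $4$-connective over any field as in Proposition \ref{prop:nakayama}.
\item We have $\Q[\eta^{-1}]\in\SH(\ZZ)_{\ge4}$.
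\item The spectrum $\Q$ is $3$-connective over any admissible ring.
\end{enumerate}
\end{prop}
\begin{proof}
Let $R$ be admissible. Then $\Q/\eta$ is $(-1)$-connective over $R$ by (A), and $\MZ\wedge\Q$ is $4$-connective over $R$ by (B) and Proposition \ref{prop:homology}. So $\Q/\eta$ is $4$-connective over $R$ by Proposition \ref{prop:hurewicz}.

This applies to all fields. By (I1) and Proposition \ref{prop:nakayama}, the pullback of $\Q$ to a field $k$ as in (1) lies in $\SH(k)_{\ge4}$. This proves (1).

We check (2) on the residue fields of $\ZZ$. Over $\FF_p$ it follows from the previous paragraph. Over $\QQ$ it follows from (I6), since $\PPP[\eta^{-1}]=0$ and so $\Q[\eta^{-1}]=\C[\eta^{-1}]$.

For (3), let $m\le2$. As $\Q/\eta$ is $4$-connective over $R$, multiplication by $\eta$ is bijective on $\pi_{m+*\alpha}\Q(R)$. Therefore $\pi_{m+*\alpha}\Q(R)=\pi_{m+*\alpha}\Q[\eta^{-1}](R)$, and this group vanishes by (2) and (A).
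\end{proof}

\section{The first stable motivic stem}\label{sec:pi1}

\begin{lemma}\label{lem:sequence}
Let $R$ be a ring satisfying (A) over which $\Q$ is $3$-connective. Suppose $\MZ$ is $0$-connective over $R$ in weights $\le n-2$. Then $\pi_{m+n\alpha}\one(R)\cong\pi_{m+n\alpha}\kq(R)$ for $m\le0$, and there is a natural exact sequence
\[
\pi_{2+n\alpha}\kq(R)\xrightarrow{\theta}K^M_{2-n}(R)\xrightarrow{\nu_*}\pi_{1+n\alpha}\one(R)\to\pi_{1+n\alpha}\kq(R)\to0 .
\]
The image of $\theta$ contains $24K^M_{2-n}(R)$. On symbols, $\nu_*$ is multiplication by $\nu$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:hurewicz} to $\E=\one$. It shows that $\pi_{m+n\alpha}\PPP(R)=0$ for $m\le1$, and that $\can\colon\pi_{2+n\alpha}\PPP(R)\to K^M_{2-n}(R)$ is bijective. Since $\Q$ is $3$-connective, $\pi_{m+n\alpha}\C(R)=0$ for $m\le1$, and $\varphi$ is surjective on $\pi_{2+n\alpha}$. As $\kappa\varphi=\can$, the map $\kappa\colon\pi_{2+n\alpha}\C(R)\to K^M_{2-n}(R)$ is bijective.

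The long exact sequence of $\one\to\kq\to\C$ now gives the statement, with the boundary map $\partial$ in place of $\nu_*$. Since $\theta\psi=24\can$, the image of $\theta$ contains all multiples of $24$, so $24\partial=0$. Define $\nu_*=t\circ\can^{-1}$, which is multiplication by $\nu$ on symbols. Lemmas \ref{lem:maps} and \ref{lem:theta} give $\nu_*=\pm(\deg\varphi_0)\partial$. As $\deg\varphi_0$ is prime to $24$, the maps $\nu_*$ and $\partial$ have the same kernel and image.
\end{proof}

It remains to find the image of $\theta$.

\begin{prop}\label{prop:field}
Over a field $k$, the image of $\theta$ is contained in $d\cdot K^M_{2-n}(k)$.
\end{prop}
\begin{proof}
Let $p$ be the exponential characteristic. For $\ell=2,3$ we show that $\theta$ vanishes modulo the $\ell$-primary part $\ell^r$ of $d$. If $p\ne2$ and $\ell\ne p$, this follows from (I7) and Lemma \ref{lem:sequence}. In the remaining cases $\ell^r$ divides $12$, and we show that $\theta'$ vanishes on $\pi_{2+*\alpha}(\kgl/\ell^r)(k)$.

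Suppose $\ell=p$. By (I2), the $1$- and $2$-lines of $\MZ/p^r$ over $k$ vanish. So every element of $\pi_{2+*\alpha}(\kgl/p^r)(k)$ is a multiple of $\beta^2$. On these elements $\theta'$ is $\pm12\can=0$, by Lemma \ref{lem:theta}.

Suppose $p=2$ and $\ell=3$. By a transfer argument we may assume $\FF_4\subset k$. The norm residue theorem gives $\pi_\star(\MZ/3)(k)=(K^M_*(k)/3)[\tau]$, where $\tau$ has degree $1-\alpha$ and is defined over $\FF_4$. Over a field, $\kgl/3$ is $0$-connective with $0$-line $K^M_*/3$. So $\tau$ lifts to a class $\tau_1$ in $\kgl/3$ over $\FF_4$. Likewise $\tau^2$ lifts to a class $\tau_2$, since the obstruction lies in $K^M_3(\FF_4)/3=0$.

The cofiber sequence in (I3) shows that $\pi_{2+*\alpha}(\kgl/3)(k)$ is generated by symbol multiples of $\tau_2$, $\beta\tau_1$ and $\beta^2$. The first two classes are sent by $\theta'$ into $K^M_4(\FF_4)/3=0$ and $K^M_2(\FF_4)/3=0$. The third is sent to $\pm12=0$.
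\end{proof}

In characteristic $2$ we need one more class. By Corollary \ref{cor:basechange}, $\pi_{2+2\alpha}\kq(\FF_2)$ is the Grothendieck--Witt group of skew-symmetric forms over $\FF_2$. The rank one form is skew-symmetric, so it defines a class
\begin{equation}\label{eq:b}
b\in\pi_{2+2\alpha}\kq(\FF_2)\quad\text{with image $\pm\beta^2$ in $\kgl$}.
\end{equation}

\begin{thm}\label{thm:one}
The conclusions of part (1) of the Main Theorem hold for every admissible ring, and for all the rings listed there.
\end{thm}
\begin{proof}
Let $R$ be admissible. By Proposition \ref{prop:Q}(3), Lemma \ref{lem:sequence} applies for every $n$. By (C) and Proposition \ref{prop:field}, the image of $\theta$ lies in $d\cdot K^M_{2-n}(R)$. If $d=24$, equality holds by Lemma \ref{lem:sequence}.

If $d=12$, then $\one$ is $0$-connective over $R$ by (A). So any $x\in K^M_{2-n}(R)\cong\pi_{(n-2)\alpha}(\one/\eta)(R)$ lifts to some $\tilde x\in\pi_{(n-2)\alpha}\one(R)$. Then $\theta(\tilde xb)=\pm12x$, and equality holds again.

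The conclusions pass to filtered colimits of rings with the same $d$. By Popescu's theorem, every ring in part (1) is such a colimit of the admissible rings listed after Definition \ref{def:adm}.
\end{proof}

\begin{cor}\label{cor:zero}
If $R$ is a local ring as in part (1) of the Main Theorem and $2\in R^\times$, there is a short exact sequence
\[
0\to K^M_2(R)/24\to\pi_1\one(R)\to R^\times/2\oplus\ZZ/2\to0 .
\]
If $k$ is a field of characteristic $2$, then $\pi_{1+n\alpha}\one(k)\cong K^M_{2-n}(k)/12$ for all $n\ge0$.
\end{cor}
\begin{proof}
Over Dedekind domains and fields containing $1/2$, the very effective cover of $\KQ$ is stable under base change \cite{Bac22}. So $\pi_1\kq(R)=GW_1(R)$, and the spinor norm and determinant identify this group with $R^\times/2\oplus\ZZ/2$ \cite{Bass}.

In characteristic $2$ we must show that $\pi_{1+n\alpha}\kq(k)=0$ for $n\ge0$. By Corollary \ref{cor:basechange} we may replace $\kq$ by $\KQ$. For $n\ge2$ the group is $L_1^s(k)=0$ \cite{C9}. For $n=1$ and then $n=0$, use the Wood sequence
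\[
\pi_{2+(n+1)\alpha}\KQ(k)\to K_{1-n}(k)\to\pi_{1+n\alpha}\KQ(k)\xrightarrow{\eta}\pi_{1+(n+1)\alpha}\KQ(k).
\]
Its first map is surjective, thanks to the classes $b$ and $[u]b$ from \eqref{eq:b}.
\end{proof}

\section{Rings of integers}\label{sec:number}

Let $A$ be a ring of $S$-integers in a number field $F$. Condition (B) fails when $\operatorname{Pic}A\ne0$, and we cannot rely on (C). We work around both problems in weight zero.

\begin{lemma}\label{lem:QA}
The spectrum $\Q$ is $3$-connective over $A$.
\end{lemma}
\begin{proof}
Write $\Q(-)$ for the spectrum of sections in a fixed weight. For a maximal ideal $\mathfrak p$, let $A^h_{\mathfrak p}$ be the henselization and $F^h_{\mathfrak p}$ its fraction field. By Nisnevich excision and continuity, the fiber of $\Q(A)\to\Q(F)$ is the sum over $\mathfrak p$ of the fibers of $\Q(A^h_{\mathfrak p})\to\Q(F^h_{\mathfrak p})$.

By Proposition \ref{prop:Q}(3), $\Q(F)$ and $\Q(A^h_{\mathfrak p})$ are $3$-connective. Since $\cd_2F^h_{\mathfrak p}=2$, Proposition \ref{prop:Q}(1) shows that $\Q(F^h_{\mathfrak p})$ is $4$-connective. So all the fibers are $3$-connective, and the lemma follows.
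\end{proof}

\begin{thm}\label{thm:two}
There is a short exact sequence
\[
0\to K_2(A)/24\to\pi_1\one(A)\to GW_1(A)\to0 .
\]
\end{thm}
\begin{proof}
The localization sequence gives $K^M_2(A)=K_2(A)$. It also gives $H^i(A,\ZZ(j))=0$ for $i>j\ge2$, where for $j=2$ we use $SK_1(A)=0$ \cite{BMS}. By (I1) and Lemma \ref{lem:QA}, Lemma \ref{lem:sequence} therefore applies with $n=0$. Moreover $\pi_1\kq(A)=GW_1(A)$ by Corollary \ref{cor:basechange}. It remains to show that $\theta(z)\in24K_2(A)$ for all $z\in\pi_2\kq(A)$.

Since $H^{-2}(A,\ZZ(0))=H^0(A,\ZZ(1))=0$, the image of $z$ in $\kgl$ is a multiple of $\beta^2$. So $\theta(z)$ is divisible by $12$ by Lemma \ref{lem:theta}, and we need only show that it vanishes modulo $8$. The map $K_2(A)\to K_2(A[1/2])$ is injective with cokernel of odd order, so we may assume $2\in A^\times$.

We use the slice tower of $\kq$ over $\ZZ[1/2]$, pulled back to $A$. By \cite[Corollary 4.4]{KRO},
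\begin{gather*}
s_0\kq=\MZ,\qquad s_1\kq=\Sigma^\alpha\MZ/2,\\
s_2\kq=\Sigma^{2\alpha}\MZ/2\vee\Sigma^{2+2\alpha}\MZ,\qquad
s_3\kq=\Sigma^{3\alpha}\MZ/2\vee\Sigma^{2+3\alpha}\MZ/2 .
\end{gather*}
The Wood sequence shows that $s_2\kq\to s_2\kgl$ is the projection to the second summand, up to sign.

Consider the component $\Sigma^{2+2\alpha}\MZ\to\Sigma^{1+3\alpha}\MZ/2$ of the first slice differential. Over $\QQ$ it is reduction modulo $2$ followed by multiplication by the generator $\tau$ of $H^0(\QQ,\ZZ/2(1))$ \cite{ARO}. The same holds over $\ZZ[1/2]$. Indeed, $\MZ/\one$ is built from spheres $S^{m+n\alpha}$ with $m,n\ge1$ by Lemma \ref{lem:Hbar}. So such an operation is determined by its value on $1$, which lies in $H^0(\ZZ[1/2],\ZZ/2(1))=\{0,\tau\}$.

The groups $\pi_2s_0\kq(A)$ and $\pi_2s_1\kq(A)$ vanish, so $z$ lifts to $f_2\kq$. Let
\[
(c,y)\in\pi_2s_2\kq(A)=H^0(A,\ZZ/2(2))\oplus K_2(A)
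\]
be the image of a lift. Then $\theta(z)=\pm12y$ by Lemma \ref{lem:theta}.

The pair $(c,y)$ is a cycle for the slice differential. Hence $\tau\bar y\in H^2(A,\ZZ/2(3))$ is the value on $c$ of an operation defined over $\ZZ[1/2]$. The class $c$ is also defined over $\ZZ[1/2]$, since $H^0(A,\ZZ/2(2))=\ZZ/2$. So $\tau\bar y$ comes from $H^2(\ZZ[1/2],\ZZ/2(3))=\{0,\tau\rho^2\}$.

By the Beilinson--Lichtenbaum theorem \cite{Gei}, multiplication by $\tau$ is injective on $H^2(A,\ZZ/2(2))$. Therefore $y\in2K_2(A)+\ZZ\{-1,-1\}$. As $2\{-1,-1\}=0$, we conclude that $12y\in24K_2(A)$.
\end{proof}

\section{All weights over $\ZZ$}\label{sec:Z}

In this section all groups are taken over $\ZZ$. We write $H^{i,j}=H^i(\ZZ,\ZZ(j))$ and use three known calculations.
\begin{itemize}
\item The groups $K_0,\dots,K_6$ are $\ZZ,\ZZ/2,\ZZ/2,\ZZ/48,0,\ZZ,0$. The images of $\eta_s$ and $\eta_s^2$ generate $K_1$ and $K_2$ \cite[Chapter VI]{Wei}.
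\item We have $H^{i,j}=0$ for $i\le0$, except that $H^{0,0}=\ZZ$. For $3\le i\le j$, the group $H^{i,j}$ is $\ZZ/2$ if $j-i$ is even and $0$ otherwise \cite{Wei}, \cite[\S10]{KRO}.
\item By \cite{C9,CHN}, $\pi_{1+n\alpha}\KQ$ is $L_1^s(\ZZ)=\ZZ/2$ for $n\ge2$. For $n=0,-2,-4$ it is, respectively,
\[
GW^s_1(\ZZ)=(\ZZ/2)^3,\qquad GW^{-s}_3(\ZZ)=\ZZ/48,\qquad GW^s_5(\ZZ)=0 .
\]
\end{itemize}

\begin{lemma}\label{lem:compare}
We have $\pi_{1+n\alpha}\kq\cong\pi_{1+n\alpha}\KQ$ for $n\ge-4$, and $\pi_{2-j\alpha}\kgl=0$ for $j\ge4$.
\end{lemma}
\begin{proof}
Let $\mathsf T=\KQ/\kq$. Then $\mathsf T/\eta=\KGL/\kgl$ is built from the $\Sigma^{q(1+\alpha)}\MZ$ with $q\le-1$ by extensions and a sequential colimit. The group $\pi_{m+n\alpha}$ of such a piece is $H^{2q-m-n,q-n}$, so
\begin{equation}\label{eq:T}
\pi_{m+n\alpha}(\KGL/\kgl)=0\quad\text{for $m\ge2$ and $n\ge-4$}.
\end{equation}
Hence $\eta\colon\pi_{m+(n-1)\alpha}\mathsf T\to\pi_{m+n\alpha}\mathsf T$ is injective for $m\ge1$ and $n\ge-4$. The target vanishes for $m\geq 1$ and $n\ge0$, by the definition of $\kq$. So $\pi_{1+n\alpha}\mathsf T=\pi_{2+n\alpha}\mathsf T=0$ for $n\ge-4$, which is the first claim.

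By (I1)--(I3), $\kgl$ is $0$-connective over $\ZZ$ and has the same $0$-line as $\MZ$. So (I3) gives exact sequences
\[
\pi_{1-(j+1)\alpha}\kgl\to\pi_{2-j\alpha}\kgl\to H^{j-2,j}\xrightarrow{\delta}H^{j+1,j+1}\to\pi_{1-j\alpha}\kgl\to H^{j-1,j}.
\]
By \eqref{eq:T}, $\pi_{1-3\alpha}\kgl\subset K_4=0$ and $\pi_{2-4\alpha}\kgl\subset K_6=0$. In particular $\delta$ is onto for $j=3$. It commutes with $\rho$, so it is onto for all $j\ge3$. Thus $\pi_{1-j\alpha}\kgl=0$ for $j\ge4$. For $j\ge5$, the map $\delta$ is a surjection between groups of order $2$, and so $\pi_{2-j\alpha}\kgl=0$.
\end{proof}

\begin{thm}\label{thm:Z}
The groups $\pi_{1+n\alpha}\one(\ZZ)$ are those listed in part (3) of the Main Theorem.
\end{thm}
\begin{proof}
Put $A_n=\pi_{1+n\alpha}\kq$. Lemma \ref{lem:compare} and the list above give $A_n=\ZZ/2$ for $n\ge2$, as well as $A_0=(\ZZ/2)^3$, $A_{-2}=\ZZ/48$ and $A_{-4}=0$. For $n\ge-4$ the Wood sequence for $\KQ$ reads
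\[
\pi_{2+(n+1)\alpha}\KQ\to K_{1-n}\to A_n\xrightarrow{\eta}A_{n+1}\to K_{-n}.
\]

For $n=1$, the first map has image $2\ZZ\subset K_0$, by Lemma \ref{lem:maps}(2) and complex realization. So $A_1$ has order $4$. The sequence for $n=0$ then shows that $A_1$ is a quotient of $A_0$. Hence $A_1=(\ZZ/2)^2$.

For $n=-1$, the first and last maps are surjective, because of $\eta_s^2$ and $\eta_s$. Hence $A_{-1}=(\ZZ/2)^2$. The sequence for $n=-4$ gives $A_{-3}=0$.

For $n\le-5$, Lemma \ref{lem:compare} and the Wood sequence for $\kq$ show that $A_n$ injects into $A_{n+1}$. So $A_n=0$ for all $n\le-3$.

The subgroup $K^M_{2-n}(\ZZ)/24$ in Theorem \ref{thm:one} is $0$ for $n\ge3$, is $\ZZ/24\{\nu\}$ for $n=2$, and is $\ZZ/2\{\rho^{2-n}\nu\}$ for $n\le1$. In each case it is a direct summand. For $n=2$, complex realization provides a retraction onto $\pi_3S=\ZZ/24$. For $n\le1$ we use real realization, which sends $\rho$ to $\pm1$ and $\nu$ to the generator of $\pi_1S=\ZZ/2$.
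\end{proof}

\begin{cor}\label{cor:relation}
The relation $12\nu=\eta^2\eta_s$ holds over $\ZZ$. Consequently, for units $u,v$ of any ring,
\[
[u]\eta\eta_s+[v]\eta\eta_s=[uv]\eta\eta_s-12[u][v]\nu .
\]
\end{cor}
\begin{proof}
The image of $\eta^2\eta_s$ in $A_2=L_1^s(\ZZ)$ is the product of $1\in L_0^s(\ZZ)$ with the topological Hopf map. This product is zero, because $1$ comes from $MSO$ under the symmetric signature \cite{Ran} and $\pi_1MSO=0$. So $\eta^2\eta_s$ is a multiple of $\nu$ by Theorem \ref{thm:one}. Complex realization shows that the multiple is $12$.

The displayed formula now follows from the relation $[uv]=[u]+[v]+\eta[u][v]$, which holds over any base; see \cite[\S2]{Ron26}.
\end{proof}

\end{document}
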